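\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ep}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Collision in a three-dimensional Euler flow]{Finite-time collision of a rigid body with a wall in a three-dimensional Euler flow with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a rigid body moving freely in a bounded container in $\bR^3$ filled with an incompressible perfect fluid. Collisions with the wall were known for symmetric irrotational flows, and for symmetric planar flows with small vorticity. We prove that a collision at nonzero speed occurs for an open set of initial data, with vorticity and without symmetry, and that the solution stays classical until the impact time $T$. The vorticity grows at most like $(T-t)^{-a}$, where $a\in[1/2,1)$ is determined by the curvatures at the contact point, and this rate is attained. The proof uses the vertical averaging method developed for the insulated conductivity problem.
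\end{abstract}

\maketitle

\section{Introduction and Main Results}
When a solid immersed in an incompressible fluid approaches a wall, it has to expel the fluid from a thin gap, and the pressure in the gap resists the motion. Whether the solid can nevertheless reach the wall in finite time is known as the collision problem. It has been studied for both viscous and perfect fluids (see, e.g., \cite{Cou,GVH,Hil,HSS,HT,HM,MR}). In a viscous fluid with the no-slip condition, a disk or a ball never reaches a flat wall \cite{Hil,HT}. This paper concerns perfect fluids.

We begin with the equations. Let $\Omega\subset\bR^3$ be a bounded smooth domain, and let $\cS$ be the closure of a bounded smooth domain with connected boundary. The body $\cS$ has mass $m>0$, center of mass $0$, and a positive definite inertia matrix $J_0$. For a position $q=(b,Q)\in\bR^3\times SO(3)$, set $\cS_q=b+Q\cS$. We call $q$ \emph{admissible} if $\cS_q\subset\Omega$, and we then write
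$$
\cF=\Omega\setminus\cS_q,\qquad \ep=\dist(\cS_q,\partial\Omega),\qquad J=QJ_0Q^{T}.
$$
A body with linear velocity $\ell=\dot b$ and angular velocity $\beta$ has the rigid velocity field $\xi(x)=\ell+\beta\times(x-b)$. We put $|\xi|=|\ell|+|\beta|$. The fluid velocity $u$ and the pressure $P$ satisfy
\begin{equation}\label{euler}
\begin{cases}
\partial_tu+(u\cdot D)u+DP=0,\quad \dv u=0&\mbox{in }\cF,\\
u\cdot\nu=0&\mbox{on }\partial\Omega,\\
u\cdot\nu=\xi\cdot\nu&\mbox{on }\partial\cS_q,\\
m\dot\ell=\int_{\partial\cS_q}P\nu,\\
J\dot\beta+\beta\times J\beta=\int_{\partial\cS_q}P\,(x-b)\times\nu,
\end{cases}
\end{equation}
where $\nu$ is the outward unit normal of $\cF$. The vorticity is $\omega=\curl u$.

Fix $\gamma\in(0,1)$. A solution is \emph{classical} if $q$ is $C^2$ in time, $u$ is $C^1$ up to the boundary, and $\|u(t)\|_{C^{1,\gamma}}$ is locally bounded in time. Such a solution conserves the energy
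$$
E=m|\ell|^2+J\beta\cdot\beta+\int_\cF|u|^2 .
$$
We use the following local theory from \cite{GST} (see \cite{HST} for Sobolev spaces). Given an admissible position, a rigid velocity, and a divergence-free $u(0)\in C^{1,\gamma}(\overline\cF)$ satisfying the boundary conditions, there is a unique classical solution. Its time of existence is bounded below when the velocities are bounded in these norms and the position stays in a compact set of admissible positions. Hence, if the maximal time $T$ is finite, then
\begin{equation}\label{continuation}
\limsup_{t\to T}\big(\|u(t)\|_{C^{1,\gamma}}+\ep(t)^{-1}\big)=\infty .
\end{equation}

When $\omega=0$, the system \eqref{euler} reduces to an ordinary differential equation for $q$. Houot and Munnier \cite{HM} justified this reduction and showed that a disk in a half-plane can hit the boundary at nonzero speed. Munnier and Ramdani \cite{MR} treated symmetric planar bodies moving along the axis of symmetry, and found how the impact speed depends on the order of tangency. See also \cite{HSS} for a symmetric body above a flat wall. In these examples the body has one degree of freedom, so its motion is determined by the conservation of energy.

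When $\omega\ne0$, no such reduction is available. The closest result that we know is due to Coutand \cite{Cou}, who proved finite-time contact for a heavy body falling in a symmetric planar flow with small vorticity. In the plane the vorticity is only transported. In three dimensions it is also stretched, and $C^{1,\gamma}$ solutions can blow up even without a body, at least for small $\gamma$ \cite{CH,Elg}. Moreover, an approaching body creates a strain of order $\ep^{-1}$, which is not integrable in time. To our knowledge, it has remained open whether a three-dimensional flow with vorticity can survive until a collision, and whether collisions persist under general perturbations of the data.

We answer both questions affirmatively. A position $q$ is a \emph{contact} if $\cS_q\subset\overline\Omega$ and $\cS_q\cap\partial\Omega\neq\emptyset$. A contact is \emph{nondegenerate} if $\cS_q\cap\partial\Omega$ is a single point, and the height of $\partial\cS_q$ above $\partial\Omega$, as a function on the common tangent plane, has a positive definite Hessian at that point. We denote the eigenvalues of this Hessian by $\kappa_1\ge\kappa_2>0$, and set
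\begin{equation}\label{def-a}
a(q)=\frac{\kappa_1}{\kappa_1+\kappa_2}\in\Big[\frac12,1\Big).
\end{equation}
For admissible $q$ near such a contact, there is a unique point $z=z(q)\in\partial\Omega$ closest to the body, and $z$ and $\ep$ are smooth functions of $q$.

Our first result says that a body which is close to a nondegenerate contact and moves toward the wall must hit it. The vorticity need not be small.

\begin{theorem}\label{thm-near}
Let $q_*$ be a nondegenerate contact, $\gamma\in(0,1)$, and $K\ge1$. There exist a neighborhood $\cU_K$ of $q_*$ and a constant $C>0$, depending only on $\Omega$, $\cS$, $m$, $J_0$, $q_*$, $\gamma$, and $K$, with the following property. Suppose that a classical solution of \eqref{euler}, with maximal interval $[0,T)$, satisfies
\begin{equation}\label{data}
q(0)\in\cU_K,\qquad E\le K,\qquad\|\omega(0)\|_{C^\gamma}\le K,\qquad\dot\ep(0)\le-1/K .
\end{equation}
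Then, with $\ep_0=\ep(0)$, the following hold.
\begin{enumerate}
\item[(i)] We have $T\le2K\ep_0$. The functions $q$, $\ell$, $\beta$ extend continuously to $t=T$, the position $q(T)$ is a nondegenerate contact, and
$$
|\dot\ep(T)-\dot\ep(0)|\le C\ep_0|\log\ep_0|^2,\qquad \dot\ep(T)\le-\frac1{2K}.
$$
\item[(ii)] For $0\le t<T$,
$$
C^{-1}\le(T-t)^{1/2}\|u(t)\|_{L^\infty}\le C,\qquad C^{-1}\le(T-t)\|Du(t)\|_{L^\infty}\le C .
$$
\item[(iii)] With $a=a(q(T))$, for $0\le t<T$,
\begin{equation}\label{vort-upper}
\|\omega(t)\|_{L^\infty}\le2\|\omega(0)\|_{L^\infty}\big(\ep_0/\ep(t)\big)^{a}.
\end{equation}
Let $e$ be a unit eigenvector for $\kappa_1$ at the contact $q(T)$. If $|\omega(0)\cdot e|\ge1/K$ on $\partial\Omega\cap B_{\sqrt{\ep_0}}(z(q(0)))$, then also
\begin{equation}\label{vort-lower}
\|\omega(t)\|_{L^\infty}\ge(2K)^{-1}\big(\ep_0/\ep(t)\big)^{a}.
\end{equation}
\end{enumerate}
\end{theorem}

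Our second result allows any initial position and any initial vorticity.

\begin{theorem}\label{thm-far}
Assume that every contact is nondegenerate, and that $\cF$ is simply connected for admissible $q$. For every admissible $q_0$, there exist a nonempty open cone $\mathcal C$ of nonzero rigid velocities and a constant $\Lambda>0$ such that the following holds. If a maximal classical solution of \eqref{euler} satisfies
$$
q(0)=q_0,\qquad\xi(0)\in\mathcal C,\qquad|\xi(0)|\ge\Lambda\|\omega(0)\|_{C^\gamma},
$$
then $T<\infty$, $\ep(t)\to0$ as $t\to T$, and $\lim_{t\to T}\dot\ep(t)<0$.
\end{theorem}

\begin{remark}
With strict inequalities, the conditions on the data in both theorems are open. Thus the collision is stable under all small admissible perturbations. Data satisfying \eqref{data} exist with any prescribed smooth vorticity $\curl w$, $w\in C^\infty(\overline\Omega)$. Indeed, one adds the Leray projection of $w$ in $\cF$ to the potential flow of Lemma \ref{lem-kirchhoff}, and the energy is bounded independently of $\ep_0$.

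The condition for \eqref{vort-lower} can be checked at $t=0$ if $\kappa_1>\kappa_2$ at $q_*$, since $e$ is then close to an eigenvector at $q_*$. For a ball and a flat piece of wall, $a=1/2$ and $e$ is any unit tangent vector. In these cases the vorticity blows up exactly like $(T-t)^{-a}$, while the integral $\int_0^T\|\omega\|_{L^\infty}dt$ of \cite{BKM} is finite.
\end{remark}

\begin{remark}
By Blaschke's rolling theorem, Theorem \ref{thm-far} applies if $\Omega$ is simply connected and satisfies the interior ball condition with radius $r_0$, and $\cS$ is convex with principal curvatures larger than $1/r_0$. We do not treat degenerate contacts, grazing approaches, or the motion after the impact.
\end{remark}

\subsection{Difficulty and our strategy}
In a collision at nonzero speed, $\ep$ is comparable to $T-t$. A bound $|Du|\le C/\ep$ then gives only $|\omega|\le C\ep^{-C}$. If this exponent exceeds $1$, the vorticity may overtake the strain that produced it, and the estimate does not close. We must therefore find the exact constant in the $\ep^{-1}$ part of $Du$, and show that the rest is integrable in time.

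The rest solves a problem with zero normal flux on both sides of a thin gap. Without vorticity, this is the insulated conductivity problem (see the survey \cite{DY}). The general bound $\ep^{-1/2}$ for the field, due to Bao, Li, and Yin \cite{BLY}, corresponds to a strain of order $\ep^{-1}$ and just fails to be enough. In dimension three the exponent was improved by Li and Yang \cite{LY}, and its optimal value was found by Dong, Li, and Yang \cite{DLY,DLY2}.

We follow the scheme by which Dong, Yang, and Zhu \cite{DYZ}, building on \cite{DLY}, treated partially flat insulators. One averages across the gap to obtain a degenerate equation whose weight is the gap width. The averaging error is a divergence term with an extra small factor, and one feeds each estimate back into this term to gain a fixed power. We carry this out for vector fields with prescribed divergence and curl. Since we have no symmetry, we replace the spherical harmonics of \cite{DYZ} by the Harnack argument of \cite{LY}.

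The averaged equation also gives the leading squeezing flow explicitly. Its largest rate of strain is $a|\dot\ep|/\ep$ up to integrable terms, with $a$ as in \eqref{def-a}. The argument closes because $a<1$. The estimates at a fixed time are in Section \ref{sec2}. Theorems \ref{thm-near} and \ref{thm-far} are proved in Sections \ref{sec3} and \ref{sec4}, respectively.

\section{Preliminary}\label{sec2}
Fix a nondegenerate contact $q_*$. By the implicit function theorem, there are $R>0$ and a neighborhood $\cU$ of $q_*$ with the following properties. For admissible $q\in\cU$, there are Euclidean coordinates $x=(x',x_3)$ centered at $z(q)$ in which the parts of $\partial\cS_q$ and $\partial\Omega$ in $\{|x'|<4R,\ |x_3|<4R\}$ are the graphs of functions $h_1$ and $h_2$. The coordinates and the functions depend smoothly on $q$, with uniform bounds, and $|h_i|\le R$. With $\delta=h_1-h_2$,
$$
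h_1(0)=\ep,\qquad h_2(0)=0,\qquad Dh_1(0)=Dh_2(0)=0,\qquad D^2\delta\ge cI .
$$
Let $\kappa_1\ge\kappa_2$ be the eigenvalues of $D^2\delta(0)$, let $\kappa=\kappa_1+\kappa_2$, and define $a(q)$ by \eqref{def-a}. After shrinking $\cU$, we have $\ep<\min\{R^2,1/2\}$ and $a(q)\le\bar a$ for a constant $\bar a\in(1/2,1)$. In this section, $q\in\cU$ is admissible, and the positive constants $c$ and $C$ do not depend on $q$.

We denote $B_r'=\{x'\in\bR^2:|x'|<r\}$ and
$$
\Omega_{x_0,r}=\{x:\ |x'-x_0'|<r,\ h_2(x')<x_3<h_1(x')\},\qquad\Omega_r=\Omega_{0,r}.
$$
On $\overline\cF$ we use the weight
$$
\rho(x)=\ep+|x-z|^2 .
$$
It is comparable to $\delta(x')$ and to $\ep+|x'|^2$ in $\Omega_{4R}$, and to $1$ outside $\Omega_R$. The ball $B_{c\rho(x)}(x)$ meets at most one of $\partial\cS_q$ and $\partial\Omega$. In $\Omega_{4R}$ we set
$$
\theta=\frac{x_3-h_2(x')}{\delta(x')},\qquad\mu=(1-\theta)Dh_2+\theta Dh_1\in\bR^2 .
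$$
Then
\begin{equation}\label{theta}
D\theta=\delta^{-1}(-\mu,1),\qquad|\mu|\le C|x'|,\qquad|D_{x'}\mu|\le C,\qquad|D_3\mu|\le C\rho^{-1/2}.
\end{equation}
Two points of the gap can be joined by a curve on which $\theta$ is constant, followed by a vertical segment, with total length comparable to their distance. Therefore, for $x,y\in\overline\cF$ and $f\in C^1(\overline\cF)$,
\begin{equation}\label{lipschitz}
|f(x)-f(y)|\le C\|f\|_{C^1}|x-y| .
\end{equation}

We first prove a local estimate by flattening and periodic reflection, as was done for scalar equations in \cite{BLY,LY,DYZ}.

\begin{lemma}\label{lem-local}
Let $2\le p<\infty$, and let $c_p\in(0,1/8)$ be sufficiently small. Suppose that $v\in C^1(\overline\cF;\bR^3)$ and $v\cdot\nu=0$ on $\partial\cF$. For $x_0\in\overline\cF$, put $r=c_p\rho(x_0)^{1/2}$ and $\cF_s=\cF\cap B_s(x_0)$. Then
\begin{equation}\label{local}
\Big(\fint_{\cF_r}|Dv|^p\Big)^{1/p}\le C_p\sup_{\cF_{4r}}\big(|\dv v|+|\curl v|\big)+\frac{C_p}r\Big(\fint_{\cF_{4r}}|v|^2\Big)^{1/2}.
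\end{equation}
The right-hand side also bounds $r^{-1}|v(x_0)|$.
\end{lemma}

\begin{proof}
Since $\rho^{1/2}$ is $1$-Lipschitz, $\rho$ is comparable to $\rho(x_0)$ on $\cF_{4r}$. Let $\rho_p>0$ be small compared with $c_p^2$. If $\rho(x_0)\ge\rho_p$, the two boundaries are uniformly separated in $B_{4r}(x_0)$, and the lemma is the classical local estimate for the div-curl system.

Assume that $\rho(x_0)<\rho_p$, and let $\delta_0=\delta(x_0')$. Then $\delta_0\le r$ and
$$
\cF_r\subset\Omega_{x_0,r}\subset\Omega_{x_0,2r}\subset\cF_{4r},
$$
and all these sets have measure comparable to $r^2\delta_0$. The map $y=(x'-x_0',\delta_0\theta(x))$ sends $\Omega_{x_0,2r}$ onto $B'_{2r}\times(0,\delta_0)$. By \eqref{theta}, $|D_xy-I|+|\mu|\le Cc_p$ and $|D\mu|\le C/r$ there. Define
$$
w(y)=\big(v'(x),\ v_3(x)-\mu(x)\cdot v'(x)\big).
$$
Then $|w|$ is comparable to $|v|$, $w_3=0$ for $y_3\in\{0,\delta_0\}$, and
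$$
|D_yw-D_xv|\le Cc_p|D_xv|+Cr^{-1}|v| .
$$
If $G$ denotes the supremum in \eqref{local}, it follows that
\begin{equation}\label{w-ineq}
|\dv w|+|\curl w|\le Cc_p|Dw|+Cr^{-1}|w|+G .
\end{equation}
Extend $w'$ evenly and $w_3$ oddly across $y_3=0$, and then periodically in $y_3$ with period $2\delta_0$. The extension is Lipschitz, and it satisfies \eqref{w-ineq} almost everywhere in $B'_{2r}\times\bR$.

For compactly supported fields $W$ on $\bR^3$ and $1<s<\infty$, we have
$$
\|DW\|_{L^s}\le C_s\big(\|\dv W\|_{L^s}+\|\curl W\|_{L^s}\big).
$$
Apply this to $w$ times a cutoff function, with $s\in\{2,6,p\}$. For small $c_p$, the first term on the right of \eqref{w-ineq} is absorbed. With $\mathcal Z_t=B_t'\times(-t,t)$ and $r\le r_1<r_2\le2r$, we get
$$
\|Dw\|_{L^s(\mathcal Z_{r_1})}\le C_p(r_2-r_1)^{-1}\|w\|_{L^s(\mathcal Z_{r_2})}+C_pGr^{3/s}.
$$
The case $s=2$ and the Sobolev inequality bound $w$ in $L^6$. The case $s=6$ then bounds $w$ in $L^\infty$, and the case $s=p$ bounds $Dw$ in $L^p(\mathcal Z_r)$. Since $\delta_0\le r$, averages over $\mathcal Z_t$ are comparable to averages over $B_t'\times(0,\delta_0)$. Returning to $v$ proves the lemma.
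\end{proof}

Next we consider the averaged equation. The decay of the oscillation below is the argument of \cite{LY}. It uses that circles are connected, so it has no analogue for planar flows.

\begin{lemma}\label{lem-reduced}
There exists $\alpha\in(0,1)$, independent of $q$, such that the following holds for $0<s<2+2\alpha$. Let $\phi\in H^1(B_R')$ satisfy $\dv(\delta D\phi)=\dv(\delta f)$ in $B_R'$, with
$$
\int_{B_R'}\delta|D\phi|^2\le M^2,\qquad\int_{B_r'}\delta|f|^2\le M^2r^s\quad\mbox{for }\sqrt\ep\le r\le R .
$$
Then $\int_{B_r'}\delta|D\phi|^2\le C_sM^2r^s$ for $\sqrt\ep\le r\le R$.
\end{lemma}

\begin{proof}
Let $\psi$ solve $\dv(\delta D\psi)=0$ in $B_r'$ with $\psi=\phi$ on $\partial B_r'$. Then
$$
\int_{B_r'}\delta|D(\phi-\psi)|^2\le M^2r^s .
$$
Let $\sqrt\ep\le t\le r/4$. On $B'_{2t}\setminus B'_{t/2}$ the weight $\delta$ is comparable to $t^2$, so the equation is uniformly elliptic there. Apply the Harnack inequality along $\partial B_t'$ to $\sup_{B'_{2t}}\psi-\psi$ and to $\psi-\inf_{B'_{2t}}\psi$. With the maximum principle, this gives
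$$
\osc_{B_t'}\psi=\osc_{\partial B_t'}\psi\le2^{-\alpha}\osc_{B'_{2t}}\psi
$$
for some $\alpha\in(0,1)$. The local boundedness estimate and the Poincar\'e inequality on $B_r'\setminus B'_{r/4}$ give
$$
\big(\osc_{B'_{r/2}}\psi\big)^2=\big(\osc_{\partial B'_{r/2}}\psi\big)^2\le Cr^{-2}\int_{B_r'}\delta|D\psi|^2 .
$$
Hence, by the Caccioppoli inequality,
$$
\int_{B_t'}\delta|D\psi|^2\le Ct^2\big(\osc_{B'_{2t}}\psi\big)^2\le C\Big(\frac tr\Big)^{2+2\alpha}\int_{B_r'}\delta|D\psi|^2 .
$$
The resulting bound is trivial for $r/4\le t\le r$. Thus $I(r)=\int_{B_r'}\delta|D\phi|^2$ satisfies
$$
I(t)\le C(t/r)^{2+2\alpha}I(r)+CM^2r^s,\qquad\sqrt\ep\le t\le r\le R .
$$
Since $s<2+2\alpha$, iteration with a small fixed ratio $t/r$ proves the lemma.
\end{proof}

From now on we fix
$$
0<\sigma<\min\{\alpha/2,\ 1-\bar a\}.
$$
In particular, $\sigma<1/2$. The next lemma is the main estimate in the gap.

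\begin{lemma}\label{lem-main}
Suppose that $v\in C^1(\overline\cF;\bR^3)$, $v\cdot\nu=0$ on $\partial\cF$, and
$$
\|v\|_{L^2(\cF)}\le M,\qquad|\dv v|+|\curl v|\le M\rho^{\sigma-1}\quad\mbox{in }\cF .
$$
Then, for every $2\le p<\infty$,
\begin{equation}\label{main-est}
|v|\le CM\rho^{\sigma-1/2},\qquad\|Dv\|_{L^2(\cF)}\le CM,\qquad\|Dv\|_{L^p(\cF)}\le C_pM\ep^{\sigma-1}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $M=1$. Let $I(r)=\int_{\Omega_r}|v|^2$. We first show that
\begin{equation}\label{morrey}
I(r)\le Cr^{2+4\sigma},\qquad\sqrt\ep\le r\le2R .
\end{equation}
By the Vitali lemma, any subset of $\cF$ can be covered by balls as in Lemma \ref{lem-local}, centered in that subset, whose fourfold dilates have bounded overlap. Summing \eqref{local} with $p=2$ gives, for $\sqrt\ep\le r\le R$,
\begin{equation}\label{gaffney}
\int_{\Omega_r}\rho|Dv|^2\le CI(2r)+C\int_{\Omega_{2r}}\rho^{2\sigma-1}\le CI(2r)+Cr^{2+4\sigma}.
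\end{equation}

Let a bar denote the average in $x_3$ over $(h_2(x'),h_1(x'))$, and define the planar field $V=\overline{v'}+\overline{v_3\mu}$. We have the exact identities
\begin{equation}\label{averaged}
\dv\big(\delta\,\overline{v'}\big)=\delta\,\overline{\dv v}=:k_1,\qquad D_1V_2-D_2V_1=\overline{\curl v\cdot(-\mu,1)}=:k_2 .
\end{equation}
The first follows by integrating $\dv v$ in $x_3$ and using $v\cdot\nu=0$. For the second, note that $v'+v_3\mu$ is the pullback of the one-form $v\cdot dx$ under the map $x'\mapsto(x',h_2+\theta\delta)$ with $\theta$ fixed. We take the exterior derivative and integrate over $\theta\in(0,1)$.

We remove $k_1$ and $k_2$ by integrating along rays. Set
$$
Y=\frac{x'}{\delta}\int_0^1tk_1(tx')\,dt,\qquad Z=(-x_2,x_1)\int_0^1tk_2(tx')\,dt .
$$
Then $\dv(\delta Y)=k_1$ and $D_1Z_2-D_2Z_1=k_2$ in the sense of distributions. Since $|k_1|\le C\delta^\sigma$, $|k_2|\le C\delta^{\sigma-1}$, and $\sigma>0$,
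$$
|Y|+|Z|\le C|x'|\delta^{\sigma-1}+\frac C{|x'|}\int_0^{|x'|}t(\ep+t^2)^{\sigma-1}dt\le C\delta^{\sigma-1/2}.
$$
By \eqref{averaged}, $V-Z=D\phi$ for some $\phi\in C^1(\overline{B_R'})$, and
$$
\dv(\delta D\phi)=\dv(\delta f),\qquad f=Y-Z+\overline{v_3\mu}.
$$
By Jensen's inequality and $|\mu|\le C|x'|$, for $\sqrt\ep\le r\le R$,
\begin{equation}\label{f-est}
\int_{B_R'}\delta|D\phi|^2\le C,\qquad\int_{B_r'}\delta|f|^2\le Cr^{2+4\sigma}+Cr^2I(r).
\end{equation}
Since $v_3=Dh_2\cdot v'$ on the lower boundary, we also have
$$
|v|\le C|\overline{v'}|+C\int_{h_2}^{h_1}|D_3v|\,dx_3 .
$$
Using $\overline{v'}=D\phi+Z-\overline{v_3\mu}$ and \eqref{gaffney}, we deduce that
\begin{equation}\label{return}
\begin{aligned}
I(r)&\le C\int_{B_r'}\delta|\overline{v'}|^2+C\int_{\Omega_r}\delta^2|Dv|^2\\
&\le C\int_{B_r'}\delta|D\phi|^2+Cr^{2+4\sigma}+Cr^2I(2r).
\end{aligned}
\end{equation}

Now we bootstrap. Suppose that $I(r)\le Cr^s$ for $\sqrt\ep\le r\le2R$, which is true for $s=0$. By \eqref{f-est}, Lemma \ref{lem-reduced}, and \eqref{return}, the same bound holds with $s$ replaced by $\min\{s+2,2+4\sigma\}$. Here the range $R\le r\le2R$ is trivial. Two steps give \eqref{morrey}.

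Finally, let $x_0$ and $r$ be as in Lemma \ref{lem-local}. The measure of $\cF_{4r}$ is at least $\rho(x_0)^2/C_p$, and $\cF_{4r}\subset\Omega_{2\rho(x_0)^{1/2}}$ when $\rho(x_0)$ is small. Thus \eqref{morrey} and $\|v\|_{L^2}\le1$ imply
$$
\fint_{\cF_{4r}}|v|^2\le C_p\,\rho(x_0)^{2\sigma-1}.
$$
Lemma \ref{lem-local} gives the first bound in \eqref{main-est}. After summation over a covering, it also gives
$$
\int_\cF|Dv|^p\le C_p\int_\cF\rho^{(\sigma-1)p}.
$$
The other two bounds follow, since $\rho\ge\ep$ and $\int_\cF\rho^{2\sigma-2}\le C+C\int_{B_R'}\delta^{2\sigma-1}dx'\le C$.
\end{proof}

We now construct the leading part of the flow. Let $\xi$ be a rigid field, and set
$$
g(x')=\xi(x',h_1(x'))\cdot(-Dh_1(x'),1),\qquad\lambda=g(0).
$$
If the body moves with velocity $\xi$, then $\dot\ep=\lambda$. To leading order, the averaged potential should solve $\dv(\delta D\phi)=-\lambda$. Since $\dv(\delta D\log\delta)=\Delta\delta=\kappa+O(|x'|)$, we define in $\Omega_{4R}$
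$$
W'=-\frac\lambda\kappa D\log\delta,\qquad W_3=\mu\cdot W'+\theta g .
$$
Thin-gap approximations of this type were used for symmetric bodies in \cite{MR,HSS}.

Let $\chi$ be a cutoff function on $\overline\cF$ which equals $1$ in $\Omega_R$ and vanishes outside $\overline{\Omega_{2R}}$. Let $\chi_1$ equal $1$ on $\partial\cS_q$ and $0$ on $\partial\Omega\setminus\overline{\Omega_R}$. We choose both to be smooth in $x$ and $q$, with uniform bounds, and put
$$
U_\xi=\chi W+(1-\chi)\chi_1\xi .
$$

\begin{lemma}\label{lem-profile}
The field $U=U_\xi$ satisfies $U\cdot\nu=\xi\cdot\nu$ on $\partial\cS_q$, $U\cdot\nu=0$ on $\partial\Omega$, and
\begin{equation}\label{U-bounds}
|U|+|\dv U|+|\curl U|\le C|\xi|\rho^{-1/2},\qquad|D^jU|\le C|\xi|\rho^{-j},\quad j=1,2.
\end{equation}
In $\Omega_R$,
\begin{equation}\label{DU}
DU=-\frac\lambda\kappa\begin{pmatrix}D^2\log\delta&0\\0&-\Delta\log\delta\end{pmatrix}+O\big(|\xi|\rho^{-1/2}\big).
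\end{equation}
If $\lambda\le0$, then for every unit vector $e$,
\begin{equation}\label{strain}
e\cdot(DU)e\le\frac{a(q)\,|\lambda|}{\max\{\ep,c\rho\}}+C|\xi|\ep^{-1/2}\quad\mbox{in }\overline\cF .
\end{equation}
\end{lemma}

\begin{proof}
The boundary conditions follow from $W\cdot(-\mu,1)=\theta g$. Outside $\Omega_R$, the field $U$ and its derivatives are bounded by $C|\xi|$. It remains to consider $W$, and we may assume $|\xi|=1$.

We have $D_3W'=0$ and $|D^jW'|\le C\delta^{-(j+1)/2}$. By \eqref{theta}, $|W_3|\le C$ and $|D_{x'}W_3|\le C\delta^{-1/2}$. One more differentiation gives $|D^2W_3|\le C\delta^{-2}$. Moreover, $D_3W_3=\delta^{-1}(D\delta\cdot W'+g)$, so
$$
\dv W=\frac{\dv(\delta W')+g}\delta=\frac{g-\lambda\Delta\delta/\kappa}\delta=O\Big(\frac{|x'|}\delta\Big).
$$
These facts prove \eqref{DU} and \eqref{U-bounds}.

By Taylor's formula, $|D\delta|^2\le2\kappa_1\delta+C|x'|^3$. Hence
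$$
D^2\log\delta\le\frac{D^2\delta}\delta\le\frac{\kappa_1+C|x'|}\delta I,
$$
and
$$
-\Delta\log\delta=\frac{|D\delta|^2}{\delta^2}-\frac{\Delta\delta}\delta\le\frac{\kappa_1-\kappa_2+C|x'|}\delta .
$$
Since $\delta\ge\max\{\ep,c\rho\}$, we obtain \eqref{strain}.
\end{proof}

For any admissible position, the Kirchhoff potential $\Phi_\xi$ of a rigid field $\xi$ is the solution with zero mean of
$$
\Delta\Phi_\xi=0\ \mbox{ in }\cF,\qquad\partial_\nu\Phi_\xi=\xi\cdot\nu\ \mbox{ on }\partial\cS_q,\qquad\partial_\nu\Phi_\xi=0\ \mbox{ on }\partial\Omega .
$$

\begin{lemma}\label{lem-kirchhoff}
For admissible $q\in\cU$, we have
$$
\|D\Phi_\xi\|_{L^2(\cF)}\le C|\xi|,\qquad\|\Phi_\xi\|_{L^\infty(\cF)}\le C|\xi||\log\ep| .
$$
\end{lemma}

\begin{proof}
Write $\xi=\curl\Psi$, where $\Psi$ is a polynomial field with $|\Psi|\le C|\xi||x-z|$ in $\Omega$. The function $\tilde\theta=\chi\theta+(1-\chi)\chi_1$ equals $1$ on $\partial\cS_q$ and $0$ on $\partial\Omega$. Hence
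$$
\curl(\tilde\theta\Psi)=\tilde\theta\xi+D\tilde\theta\times\Psi
$$
has the same normal component on $\partial\cF$ as $D\Phi_\xi$, and it is bounded by $C|\xi|\rho^{-1/2}$. Among divergence-free fields with this normal component, $D\Phi_\xi$ has the least $L^2$ norm. Since $\int_\cF\rho^{-1}\le C$, the first bound follows.

By \eqref{U-bounds}, Lemma \ref{lem-main} now applies to $D\Phi_\xi-U_\xi$ with $M=C|\xi|$. Thus $|D\Phi_\xi|\le C|\xi|\rho^{-1/2}$. In particular, the oscillation of $\Phi_\xi$ on $\cF\setminus\Omega_R$ is at most $C|\xi|$. In $\Omega_R$ we integrate along radial curves on which $\theta$ is constant, and use $\int_0^R(\ep+r^2)^{-1/2}dr\le C|\log\ep|$.
\end{proof}

\section{The case when the body starts near the wall}\label{sec3}
For rigid fields $\xi$ and $\tilde\xi$ with parameters $(\ell,\beta)$ and $(\tilde\ell,\tilde\beta)$, define
\begin{equation}\label{metric}
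\cM_q(\xi,\tilde\xi)=m\ell\cdot\tilde\ell+J\beta\cdot\tilde\beta+\int_\cF D\Phi_\xi\cdot D\Phi_{\tilde\xi}.
\end{equation}
We first recall the added mass form of Newton's laws (cf.\ \cite{HST,GST}). It holds at every admissible position.

\begin{lemma}\label{lem-newton}
For a classical solution, let $\zeta=\dot\ell+\dot\beta\times(x-b)$. Then, for every rigid field $\tilde\xi$,
\begin{equation}\label{newton}
\cM_q(\zeta,\tilde\xi)=-(\beta\times J\beta)\cdot\tilde\beta+\int_\cF\Phi_{\tilde\xi}\tr\big((Du)^2\big)+\int_{\partial\cF}\Phi_{\tilde\xi}\,H .
\end{equation}
Here $H$ is a quadratic form in $(u(x),\ell,\beta)$ whose coefficients depend only on $(q,x)$ and are uniformly bounded.
\end{lemma}

\begin{proof}
A fluid trajectory $X(t)$ satisfies $\ddot X=-DP$. If it lies on $\partial\cS_q$, then $X=b+QY$ with $Y(t)\in\partial\cS$. We have $Q\dot Y=u-\xi$ and
$$
\ddot X=\zeta+\beta\times\big(\beta\times(X-b)\big)+2\beta\times(u-\xi)+Q\ddot Y .
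$$
The normal component of $\ddot Y$ is given by the second fundamental form of $\partial\cS$ evaluated at $\dot Y$. Thus $\partial_\nu P=-\zeta\cdot\nu+H$ on $\partial\cS_q$, with $H$ as stated. In the same way, $\partial_\nu P=H$ on $\partial\Omega$. Also, $-\Delta P=\tr((Du)^2)$ in $\cF$. By \eqref{euler} and Green's formula,
$$
m\dot\ell\cdot\tilde\ell+(J\dot\beta+\beta\times J\beta)\cdot\tilde\beta=\int_{\partial\cF}P\,\partial_\nu\Phi_{\tilde\xi}=\int_{\partial\cF}\Phi_{\tilde\xi}\,\partial_\nu P-\int_\cF\Phi_{\tilde\xi}\,\Delta P .
$$
Since $\int_{\partial\cS_q}\Phi_{\tilde\xi}\,\zeta\cdot\nu=\int_\cF D\Phi_{\tilde\xi}\cdot D\Phi_\zeta$, this is \eqref{newton}.
\end{proof}

Along each trajectory, the vorticity satisfies
\begin{equation}\label{cauchy}
\frac d{dt}\,\omega(t,X(t))=(Du)\,\omega .
\end{equation}
Comparing two trajectories and using \eqref{lipschitz}, we obtain for the H\"older seminorm
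\begin{equation}\label{holder}
[\omega(t)]_\gamma\le[\omega(0)]_\gamma+C\int_0^t\big(\|u\|_{C^1}[\omega]_\gamma+\|\omega\|_{L^\infty}[Du]_\gamma\big)\,ds .
\end{equation}
We also need the Schauder estimate for the div-curl system with prescribed normal component (see \cite{BW}). We use its local form on balls of radius $c\ep$. Each such ball meets at most one boundary, so the constants are uniform after rescaling. This gives
\begin{equation}\label{schauder}
\|u\|_{C^{1,\gamma}}\le C[\omega]_\gamma+C\ep^{-2}\big(\|\omega\|_{L^\infty}+\|u\|_{L^\infty}+|\xi|\big).
\end{equation}

In the rest of this section, the solution satisfies \eqref{data}. Constants may depend on the quantities listed in Theorem \ref{thm-near}, but not on $\cU_K$, $\ep_0$, or $t$. Shrinking $\cU_K$ makes $\ep_0$ as small as we wish. The conservation of energy gives $|\xi|\le C$. We write
$$
u=U_\xi+v ,
$$
so that $v\cdot\nu=0$ on $\partial\cF$, and consider the conditions
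\begin{gather}
q\in\cU,\qquad\dot\ep\le-\frac1{2K},\label{B1}\\
|\omega|\le9K+\rho^{-\bar a}\quad\mbox{in }\overline\cF,\label{B2}\\
\|Dv\|_{L^\infty}\le\ep^{\sigma/2-1}.\label{B3}
\end{gather}

\begin{lemma}\label{lem-bootstrap}
If $\cU_K$ is sufficiently small, then \eqref{B1}--\eqref{B3} hold on $[0,T)$. Moreover, there is a constant $N$ such that, on $[0,T)$,
\begin{equation}\label{conclusions}
|v|\le C\rho^{\sigma-1/2},\qquad|\dot\ell|+|\dot\beta|+|\ddot\ep|\le C|\log\ep|^2,\qquad\|u\|_{C^{1,\gamma}}\le C\ep^{-N}.
\end{equation}
\end{lemma}

\begin{proof}
Assume that \eqref{B1}--\eqref{B3} hold on $[0,\tau]$, where $\tau<T$. We show that they hold there with strict inequalities. By \eqref{B1}, for $0\le s\le t\le\tau$ and any function $F\ge0$,
\begin{equation}\label{time}
t-s\le2K\ep(s),\qquad\int_s^tF(\ep(t'))\,dt'\le2K\int_{\ep(t)}^{\ep(s)}F(r)\,dr .
\end{equation}
By \eqref{U-bounds}, \eqref{B2}, and $1/2<\bar a<1-\sigma$, we have
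$$
\|v\|_{L^2}\le C,\qquad|\dv v|+|\curl v|\le C\rho^{\sigma-1}.
$$
Hence \eqref{main-est} holds with $M=C$. In particular,
\begin{equation}\label{u-bound}
|v|\le C\rho^{\sigma-1/2},\qquad|u|\le C\rho^{-1/2}.
\end{equation}

\emph{Step 1: the motion of the body.} By \eqref{main-est}, \eqref{U-bounds}, and \eqref{u-bound},
$$
\int_\cF|Du|^2+\int_{\partial\cF}|H|\le C+C\int_{B_R'}\frac{dx'}\delta\le C|\log\ep| .
$$
Take $\tilde\xi=\zeta$ in \eqref{newton}. Since $\cM_q(\zeta,\zeta)\ge c|\zeta|^2$, Lemma \ref{lem-kirchhoff} yields $|\zeta|\le C|\log\ep|^2$. As $\ep$ is a smooth function of $q$, the same bound holds for $\ddot\ep$. By \eqref{time},
\begin{equation}\label{speed}
|\dot\ep(t)-\dot\ep(0)|\le C\ep_0|\log\ep_0|^2,\qquad|q(t)-q(0)|\le C\ep_0 .
\end{equation}
For small $\cU_K$, it follows that $\dot\ep\le-3/(4K)$ and that $q$ stays in a fixed compact subset of $\cU$.

\emph{Step 2: the size of the vorticity.} Fix $t\le\tau$ and a trajectory $X$, and write $\rho(s)$ for the weight at time $s$ and at the point $X(s)$. By \eqref{u-bound},
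$$
|\dot\rho|=|\dot\ep+2(X-z)\cdot(u-\dot z)|\le C .
$$
By \eqref{time}, for $s\le t$ we therefore have
\begin{equation}\label{rho-compare}
\rho(t)\le\rho(s)+C\ep(s)\le C\rho(s).
\end{equation}
By \eqref{cauchy}, $\omega$ either vanishes identically along $X$ or does not vanish there. In the second case, \eqref{strain} and \eqref{B3} give
\begin{equation}\label{log-omega}
\frac d{ds}\log|\omega(s,X(s))|\le\frac{a(q(s))\,|\dot\ep(s)|}{\max\{\ep(s),c\rho(s)\}}+C\ep(s)^{\sigma/2-1}.
\end{equation}
The integral of the last term is at most $C\ep_0^{\sigma/2}\le1$. By \eqref{rho-compare}, the integral of the first term over $(0,t)$ is at most
$$
\bar a\int_0^{\ep_0}\frac{dr}{\max\{r,c\rho(t)\}}\le1+\bar a\log\Big(1+\frac{\ep_0}{c\rho(t)}\Big).
$$
Since $\exp(2)<8$, for small $\ep_0$ we conclude that
$$
|\omega|\le8K\Big(1+\frac{\ep_0}{c\rho}\Big)^{\bar a}\le8K+C\ep_0^{\bar a}\rho^{-\bar a}\le8K+\frac12\rho^{-\bar a}.
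$$

\emph{Step 3: the gradient of the remainder.} By \eqref{U-bounds}, \eqref{B3}, and \eqref{u-bound}, we have $\|u\|_{C^1}\le C/\ep$. Then \eqref{holder} and \eqref{schauder} give
$$
[\omega(t)]_\gamma\le K+C\int_0^t\big(\ep^{-1}[\omega]_\gamma+\ep^{-4}\big)\,ds .
$$
By \eqref{time}, $\int_0^t\ep^{-1}ds\le2K|\log\ep(t)|$ and $\int_0^t\ep^{-4}ds\le C\ep(t)^{-3}$. Gronwall's inequality yields a constant $N\ge3$ such that
\begin{equation}\label{poly}
[\omega]_\gamma\le C\ep^{-N}.
\end{equation}
By \eqref{schauder}, \eqref{U-bounds}, and \eqref{lipschitz}, also $\|u\|_{C^{1,\gamma}}+[Dv]_\gamma\le C\ep^{-N}$.

For $r\le\ep$ and $x\in\overline\cF$, the set $\cF\cap B_r(x)$ has measure at least $cr^3$. Comparing $Dv(x)$ with its average over this set, we get
$$
\|Dv\|_{L^\infty}\le Cr^{-3/p}\|Dv\|_{L^p}+Cr^\gamma[Dv]_\gamma .
$$
The constant $N$ has been fixed without reference to $p$. We now choose $r=\ep^{N/\gamma}$ and $p=12N/(\gamma\sigma)$. By \eqref{main-est}, for small $\ep_0$,
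\begin{equation}\label{improved}
\|Dv\|_{L^\infty}\le C\ep^{3\sigma/4-1}+C\le\frac12\ep^{\sigma/2-1}.
\end{equation}

Thus all three conditions are improved on $[0,\tau]$. At $t=0$, the conditions \eqref{B1}, \eqref{B2}, and \eqref{poly} follow from \eqref{data}. The proof of \eqref{improved} at a given time uses only these three conditions at that time, so \eqref{B3} also holds at $t=0$. The quantities in \eqref{B1}--\eqref{B3} are continuous in time. Therefore these conditions hold on all of $[0,T)$, and so do the bounds \eqref{conclusions} obtained along the way.
\end{proof}

\subsection{Proof of Theorem \ref{thm-near}}
\begin{proof}
By \eqref{B1}, $\ep$ is decreasing and $T\le2K\ep_0$. If the limit of $\ep$ at $T$ were positive, the last bound in \eqref{conclusions} would contradict \eqref{continuation}. Hence $\ep(t)\to0$. By \eqref{conclusions} and \eqref{time}, $\dot\ell$ and $\dot\beta$ are integrable on $(0,T)$, so $q$, $\ell$, and $\beta$ have limits at $T$. The contact $q(T)$ lies in $\cU$ and is therefore nondegenerate. Together with \eqref{B1} and \eqref{speed}, this proves (i). It also shows that $\ep(t)$ is comparable to $T-t$.

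The upper bounds in (ii) follow from \eqref{u-bound}, \eqref{U-bounds}, and \eqref{B3}. For the lower bounds, note that $|U_\xi|\ge c\ep^{-1/2}$ at points of the gap with $|x'|=\sqrt\ep$, and that $D_3(U_\xi)_3=\dot\ep/\ep$ at $z$. By \eqref{u-bound} and \eqref{B3}, the contributions of $v$ are smaller by a factor $C\ep^{\sigma/2}$.

The function $a(q)$ is Lipschitz, so $|a(q(t))-a|\le C\ep(t)$. Thus \eqref{log-omega} implies
$$
\frac d{dt}\log|\omega(t,X(t))|\le-a\frac{\dot\ep}\ep+C\ep^{\sigma/2-1}.
$$
Integrating, and taking $\ep_0$ so small that $\exp(C\ep_0^{\sigma/2})\le2$, we obtain \eqref{vort-upper}.

It remains to prove \eqref{vort-lower}. Fix $t_1<T$, and let $X$ be the trajectory with $X(t_1)=z(q(t_1))$. It lies on $\partial\Omega$. Put $d=|X-z|$. As long as $d<R$, we have $X-z=(x',h_2(x'))$ in the coordinates of Section \ref{sec2}, and
$$
(X-z)\cdot U_\xi=\frac{|\dot\ep|}\kappa\,\frac{x'\cdot D\delta}\delta+h_2\,Dh_2\cdot W'\ge-Cd .
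$$
Here we used $x'\cdot D\delta\ge0$. Since $|v|+|\dot z|\le C\ep^{\sigma-1/2}$, it follows that $\dot d\ge-C\ep^{\sigma-1/2}$ almost everywhere. Integrating backward from $t_1$ gives
$$
d(t)\le C\ep(t)^{\sigma+1/2}<\ep(t)^{1/2}<R .
$$
By continuity, this holds for all $t\in[0,t_1]$. Along $X$ we therefore have
$$
\delta=\ep\big(1+O(\ep^{2\sigma})\big),\qquad|D\delta|^2\le C\ep^{1+2\sigma},\qquad D^2\delta=D^2\delta(0)+O(\ep^{1/2}).
$$

Let $A(q)$ be the symmetric linear map whose matrix in the coordinates of Section \ref{sec2} has the diagonal blocks $D^2\delta(0)/\kappa$ and $-1$. Then $|A(q(t))-A(q(T))|\le C\ep(t)$ and $A(q(T))e=ae$. By \eqref{DU} and \eqref{B3},
$$
Du(t,X(t))=-\frac{\dot\ep}\ep A(q(T))+O(\ep^{\sigma/2-1}).
$$
Set $y(t)=(\ep(t)/\ep_0)^a\,\omega(t,X(t))\cdot e$. By \eqref{cauchy} and \eqref{vort-upper}, $|\dot y|\le C\ep^{\sigma/2-1}$. Since $d(0)<\sqrt{\ep_0}$, the assumption gives $|y(0)|\ge1/K$. Hence
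$$
|y(t_1)|\ge\frac1K-C\ep_0^{\sigma/2}\ge\frac1{2K},
$$
which proves \eqref{vort-lower}.
\end{proof}

\section{The case when the body starts at an arbitrary position}\label{sec4}
In this section, the assumptions of Theorem \ref{thm-far} are in force. We identify $\dot q$ with the rigid field $\xi$, and use the following form of Kirchhoff's theory, established in \cite{HM}. The form $\cM_q$ in \eqref{metric} is a smooth Riemannian metric on the set of admissible positions. A curve $q(t)$, together with $u=D\Phi_\xi$, solves \eqref{euler} if and only if it is a geodesic of this metric. Consequently, \eqref{newton} with $u=D\Phi_\xi$ is the geodesic equation.

\begin{lemma}\label{lem-geodesic}
Let $q_0$ be admissible. There is $c_0>0$ such that, for every sufficiently small $\ep_1>0$, some unit speed geodesic $\bar q$ on an interval $[0,t_1]$ satisfies
$$
\bar q(0)=q_0,\qquad\ep(\bar q(t))\ge\ep(\bar q(t_1))=\ep_1,\qquad\frac d{dt}\ep(\bar q(t))\Big|_{t=t_1}\le-c_0 .
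$$
\end{lemma}

\begin{proof}
The set of contacts is compact. Hence finitely many of the neighborhoods $\cU$ of Section \ref{sec2} cover all admissible positions with small $\ep$. At these positions $\ep$ is smooth. The unit translation in the $x_3$ direction increases $\ep$ at unit rate, and its length in the metric $\cM$ is bounded by Lemma \ref{lem-kirchhoff}. Thus $|\operatorname{grad}\ep|_\cM\ge c_0$ for small $\ep$, with $c_0$ independent of $\ep$.

By translating the body, we can join $q_0$ to the hypersurface $\Sigma=\{\ep=\ep_1\}$. Until it first meets $\Sigma$, any curve from $q_0$ stays in the compact set of admissible positions with $\ep\ge\ep_1$. Therefore there is a shortest curve $\bar q$ from $q_0$ to $\Sigma$, and it lies in this set. When parametrized by arc length, it is a geodesic. By the first variation formula it meets $\Sigma$ orthogonally. At its endpoint the derivative of $\ep$ is thus $-|\operatorname{grad}\ep|_\cM\le-c_0$.
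\end{proof}

To pass to flows with vorticity, we use that the vorticity is negligible for fast motions. This rescaling is familiar from the control theory of the Euler equations, and was applied to immersed bodies in \cite{GKS}.

\subsection{Proof of Theorem \ref{thm-far}}
\begin{proof}
Let $K=\max\{2,2/c_0\}$. By compactness, there is $\ep_*>0$ such that every admissible position with $\ep<\ep_*$ lies in one of the neighborhoods $\cU_K$ of Theorem \ref{thm-near}. Fix a small $\ep_1<\ep_*$. Let $\bar q$ and $t_1$ be given by Lemma \ref{lem-geodesic}, and let $\bar\xi$ be the initial velocity of $\bar q$. Below, $C$ may depend on $\ep_1$ and $t_1$.

First consider data with
\begin{equation}\label{small-data}
q(0)=q_0,\qquad|\xi(0)-\bar\xi|<\eta,\qquad\|\omega(0)\|_{C^\gamma}\le\eta,
\end{equation}
where $0<\eta<|\bar\xi|$ is small. The field $w=u-D\Phi_\xi$ is divergence free and tangent to $\partial\cF$, and $\curl w=\omega$. Since $\cF$ is simply connected, the estimate of \cite{BW} gives
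$$
\|w\|_{C^{1,\gamma}}\le C\|\omega\|_{C^\gamma}.
$$
The constant is uniform on the compact set of admissible positions with $\ep\ge\ep_1/2$. In particular, $E=\cM_{q_0}(\xi(0),\xi(0))+\|w(0)\|^2_{L^2}\le2$ for small $\eta$.

As long as $t\le t_1$, $\ep\ge\ep_1/2$, and $\|\omega\|_{C^\gamma}\le1$, we have $\|u\|_{C^{1,\gamma}}\le C$. Then \eqref{cauchy}, \eqref{holder}, and Gronwall's inequality give $\|\omega\|_{C^\gamma}\le C\eta$, and so $\|w\|_{C^1}\le C\eta$. By \eqref{newton}, $q$ solves the geodesic equation up to an error bounded by $C\eta$. Another application of Gronwall's inequality yields
$$
|q-\bar q|+|\dot q-\dot{\bar q}|\le C\eta .
$$
For small $\eta$, these bounds keep $\ep>\ep_1/2$ and $\|\omega\|_{C^\gamma}<1$. By continuity and \eqref{continuation}, the solution exists on $[0,t_1]$, and
$$
\ep(t_1)<\ep_*,\qquad\dot\ep(t_1)\le-c_0/2,\qquad\|\omega(t_1)\|_{C^\gamma}\le1 .
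$$
Theorem \ref{thm-near}, applied from the time $t_1$, shows that the solution ends in a collision at nonzero speed.

Finally, for $L>0$ the system \eqref{euler} is invariant under
$$
(q,u,P)(t)\mapsto(q,Lu,L^2P)(Lt).
$$
Let $\mathcal C=\{L\xi:\ L>0,\ |\xi-\bar\xi|<\eta\}$ and $\Lambda=2|\bar\xi|/\eta$. Suppose that $\xi(0)=L\xi$ with $|\xi-\bar\xi|<\eta$, and that $|\xi(0)|\ge\Lambda\|\omega(0)\|_{C^\gamma}$. Then $L^{-1}\|\omega(0)\|_{C^\gamma}\le|\xi|/\Lambda\le\eta$. The solution is therefore a rescaling of one that satisfies \eqref{small-data}, and the theorem follows.
\end{proof}

\end{document}
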